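\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\Reach}{\mathrm{Reach}}

\title{Approximation Schemes for Steiner Forest and Relay Placement\\ on Geometric Intersection Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Steiner Forest on intersection graphs in the plane, where a solution pays for the vertices it uses. We obtain polynomial-time approximation schemes in three settings.
\begin{enumerate}
\item Unit disk graphs, and intersection graphs of similarly sized connected fat objects, even if an arbitrary set of vertices is free.
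\item The Euclidean plane, where the task is to connect given pairs of points by placing the fewest relays of unit range. This includes Steiner Tree with Minimum Number of Steiner Points. The best ratios we know of were $1+\ln 4+\eps$ for trees and $5$ for forests.
\item String graphs with no $K_{t,t}$ subgraph, for every fixed $t$.
\end{enumerate}
The first and third results extend the planar scheme of Bateni, Hajiaghayi, and Marx [JACM'11]. The proofs build on the way Kisfaludi-Bak and Marx [STOC'26] handle Steiner Tree on fat objects, and rest on a structure theorem that holds in all string graphs. The choice of objective is essential: if a solution pays for its edges, then Steiner Forest is APX-hard on unit disk graphs.
\end{abstract}

\section{Introduction}

A polynomial-time approximation scheme (PTAS) finds, for each fixed $\eps>0$, a solution within a factor $1+\eps$ of the optimum in polynomial time. For network design in planar graphs, most such schemes follow a plan due to Klein~\cite{Klein06,Klein08}. One computes a \emph{spanner}, which is a subgraph of size $O_\eps(\opt)$ containing a near-optimal solution. One then contracts a small part of the spanner to make its treewidth bounded, and finishes by dynamic programming. Borradaile, Klein, and Mathieu~\cite{BKM09} carried this out for Steiner Tree.

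In Steiner Forest only prescribed pairs of terminals have to be connected. This is harder in two ways: the solution need not be connected, and the problem is NP-hard already at treewidth~3~\cite{BHM11}. Both obstacles have been overcome in planar graphs.

\begin{theorem}[Planar Steiner Forest~\cite{BHM11}]
Steiner Forest has a PTAS on edge-weighted planar graphs.
\end{theorem}

A PTAS is also known for Euclidean Steiner Forest~\cite{BKM15}. Geometric intersection graphs are covered by neither result. They contain large cliques, and two paths can cross without sharing a vertex, so switching from one to the other has a price. Kisfaludi-Bak and Marx recently showed how to deal with this for a single tree.

\begin{theorem}[Geometric Steiner Tree~\cite{KM26}]
Unweighted Steiner Tree and Subset TSP have efficient approximation schemes on intersection graphs of similarly sized connected fat polygons.
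\end{theorem}

Forests are not considered in~\cite{KM26}. To our knowledge, only constant-factor approximations were known for Steiner Forest on unit disk graphs.

A continuous version of the question is older. In \textsc{Relay Placement} we are given a finite set $P\subset\mathbb{Q}^2$ and some pairs of its points. Two points can communicate if their distance is at most $1$. The goal is to add the fewest points so that every given pair is connected. When all pairs are given, this is Steiner Tree with Minimum Number of Steiner Points. Lin and Xue~\cite{LX99} proved that problem NP-hard and gave a $5$-approximation. The ratio was improved to $3$ by Chen et al.~\cite{Chen00}, and eventually to $1+\ln4+\eps$ by Cohen and Nutov~\cite{CN18}, who also gave a $5$-approximation for arbitrary pairs. A variant in which relays have a longer range, given in the input, has no PTAS unless $\mathrm{P}=\mathrm{NP}$~\cite{Efrat16}.

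\subsection{Our results}

As in~\cite{KM26}, we measure a solution by its vertices. We also allow some vertices to be free.

\begin{quote}
\textsc{Steiner Forest}\\
\textbf{Input:} A graph $G$, weights $\omega:V(G)\to\{0,1\}$, and a set of \emph{demands}, which are pairs of distinct vertices called \emph{terminals}.\\
\textbf{Output:} A set $F\subseteq V(G)$ of minimum weight such that each demand lies in one component of $G[F]$.
\end{quote}

Call a family of disks or connected polygons \emph{$\alpha$-uniform} if each member contains a disk of radius $1$ and has diameter at most $\alpha$. After scaling, similarly sized connected fat objects are $\alpha$-uniform for a constant $\alpha$. Intersection graphs are always given with a representation.

\begin{theorem}[Geometric Steiner Forest PTAS]\label{thm:fat}
For every fixed $\alpha$, \textsc{Steiner Forest} has a PTAS on intersection graphs of $\alpha$-uniform families.
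\end{theorem}

\begin{theorem}[Relay Placement PTAS]\label{thm:relay}
For every fixed $\eps>0$, a $(1+\eps)$-approximate solution of \textsc{Relay Placement} can be found in time polynomial in the input size and the number of points returned.
\end{theorem}

Both theorems are derived from a result that needs neither fatness nor similar size. A \emph{string graph} is an intersection graph of arbitrary connected objects in the plane. A graph is \emph{$K_{t,t}$-free} if it has no $K_{t,t}$ subgraph.

\begin{theorem}[PTAS for sparse string graphs]\label{thm:sparse}
For every fixed $t$, \textsc{Steiner Forest} has a PTAS on $K_{t,t}$-free string graphs in which the terminals have weight $1$ and the vertices of weight $0$ form an independent set. In particular, this holds when all weights are $1$.
\end{theorem}

Planar graphs are $K_{3,3}$-free string graphs, and edge lengths can be simulated in them by subdivision, so this generalizes the planar theorem. Some sparsity assumption is needed, since the APX-hardness results of~\cite{KM26} apply to Steiner Tree on general string graphs.

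For a tree it makes no difference whether one counts vertices or edges. For a forest it does.

\begin{theorem}[APX-hardness of the edge objective]\label{thm:hard}
Finding a Steiner forest with the fewest edges is APX-hard on unit disk graphs.
\end{theorem}

Unlike the schemes of~\cite{KM26}, ours are not efficient: the exponent of the running time depends on $\eps$. They do not cover arbitrary vertex weights, or disk graphs with both unbounded radii and unbounded cliques.

\paragraph{Techniques of independent interest.}
\begin{itemize}
\item Our \emph{structure theorem} (Theorem~\ref{thm:structure}) approximates all trees on a given connected vertex set simultaneously, in any string graph. Its proof does not use a mortar graph.
\item We prove a \emph{contraction decomposition} for all $K_{t,t}$-free string graphs (Theorem~\ref{thm:contract}).
\end{itemize}
String graphs are known to embed into planar graphs with constant distortion~\cite{Davies25,CCTZ26}, and with distortion $1+\eps$ up to a polylogarithmic additive error~\cite{CCTZ26}. These errors are too large for our purpose, and we do not use the embeddings.

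\subsection{Organization}

Section~\ref{sec:overview} outlines the proof and Section~\ref{sec:prelim} collects the tools that we cite. Sections~\ref{sec:strips} and~\ref{sec:structure} prove the structure theorem. Sections~\ref{sec:spanner}--\ref{sec:algo} supply the spanner, the contraction decomposition, and the dynamic program, which together give Theorem~\ref{thm:sparse}. Section~\ref{sec:sparsify} derives Theorems~\ref{thm:fat} and~\ref{thm:relay}, and Section~\ref{sec:lower} proves Theorem~\ref{thm:hard}.

\section{Overview}\label{sec:overview}

\subsection{The techniques of Klein and of Kisfaludi-Bak and Marx}

Klein~\cite{Klein06} starts from a tree spanning the terminals and adds shortcuts until every face is bounded by two nearly shortest paths. The result is called the \emph{skeleton}. Kisfaludi-Bak and Marx~\cite{KM26} draw such a skeleton through the objects of an intersection graph. Rerouting a solution along it now costs an additive constant at each junction. Their key idea is to leave the solution unchanged in a bounded neighborhood of the skeleton. Whatever escapes from this neighborhood is long enough to pay for the additive errors. We use this idea, and two more from the same paper: lifting contraction decompositions from a planar proxy, and thinning cliques with the help of hub vertices.

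\subsection{Solving Steiner Forest in intersection graphs}

\paragraph{(NEW) Trees inside a face.}
The Steiner tree analysis of~\cite{BKM09,KM26} cuts faces into bricks along noncrossing columns, and the uncrossing in~\cite{KM26} relies on fatness. We instead break the far part of the solution into trees with a bounded number of leaves. Consider such a tree of size $w$. If the face is much narrower than $w$ at the leaves on one side, the tree can be moved to the other side. Otherwise the face has width comparable to $w$ near the tree, and we precompute all Steiner trees of that scale there. Each location is charged for a bounded number of scales. This argument is purely metric.

\paragraph{(NEW) Large objects.}
Free vertices merge into objects of unbounded diameter. The neighborhood of the skeleton is then too large to serve as a spanner. We use the sparsity of the graph to keep only a linear number of its small connected pieces. In the contraction step we first buy the few vertices of high degree, and then build a planar proxy in which every node meets a bounded number of objects.

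\paragraph{Forests.}
Prize-collecting clustering~\cite{BHM11} reduces the spanner construction to connected vertex sets. On bounded treewidth we adapt the dynamic programs of~\cite{BHM11,FL24} to vertex weights.

\section{Preliminaries}\label{sec:prelim}

We assume that instances are feasible and that $0<\eps\le 1/2$. It suffices to obtain ratio $1+O(\eps)$. The notation $O_\eps(\cdot)$ hides factors depending on $\eps$, and also on $t$ or $\alpha$ where these occur. ``Polynomial time'' refers to fixed values of these parameters. A vertex set is \emph{connected} if it induces a connected subgraph, and distances count edges. For $X\subseteq V(G)$, the graph $G/X$ is obtained by contracting each component of $G[X]$.

\paragraph{Representations.}
A \emph{representation} of a string graph $G$ is a plane graph $H$ together with a nonempty connected set $R_v\subseteq V(H)$ for each $v\in V(G)$, such that $uv\in E(G)$ exactly if $R_u\cap R_v\ne\emptyset$. Elements of $V(H)$ are called \emph{nodes}, and we identify the vertex $v$ with the \emph{object} $R_v$. For polygons or disks, take a node for each vertex, edge, and face of their arrangement, and join each edge to its endpoints and its incident faces. Induced subgraphs and contractions of $G$ inherit representations.

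\begin{observation}\label{obs:chop}
A tree $T$ with at least $s$ edges can be split into $J\le |V(T)|/s$ edge-disjoint subtrees with between $s$ and $3s$ edges each. Their vertex counts sum to $|V(T)|+J-1$. Call a vertex \emph{shared} if it is in two or more subtrees. There are at most $J$ shared vertices, and they occur in the subtrees at most $2J$ times in total.
\end{observation}

\begin{proof}
Root $T$ and repeatedly cut off a lowest subtree with between $s$ and $2s$ edges. Add the remainder, which has fewer than $s$ edges, to the last subtree. The counts follow because a tree has one more vertex than it has edges.
\end{proof}

\paragraph{Known tools.}

\begin{theorem}[Borchers and Du~\cite{BD97}]\label{thm:bd}
Let $F$ be a connected graph, $A\subseteq V(F)$ with $|A|\ge2$, and $r\ge1$ an integer. There are subtrees $F_i$ of $F$ and sets $A_i\subseteq A\cap V(F_i)$ with $2\le|A_i|\le 2^r$ such that the $A_i$ form a connected hypergraph on $A$, $\sum_i(|A_i|-1)=|A|-1$, and $\sum_i|E(F_i)|\le(1+1/r)|V(F)|$.
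\end{theorem}

\begin{theorem}[Prize-collecting clustering~{\cite[Section~3]{BHM11}}]\label{thm:pc}
Given a graph with nonnegative edge lengths and vertex potentials $\phi_v\ge 0$, one can find in polynomial time a subgraph $Z$ of length at most $2\sum_v\phi_v$ with the following property. For every subgraph $F$ there is a vertex set $Q$, of total potential at most the length of $F$, such that any two vertices outside $Q$ that are connected in $F$ are connected in $Z$.
\end{theorem}

\begin{theorem}[Planar contraction decomposition~\cite{Klein08,DHM10}]\label{thm:planarcd}
For every $k\ge2$, one can partition the edges of a planar graph into $k$ sets in polynomial time, so that contracting any one set gives a graph of treewidth $O(k)$.
\end{theorem}

Given a linear order of $V(G)$, let $\Reach_q(v)$ be the set of vertices $u$ for which there is a $v$--$u$ path of length at most $q$ whose smallest vertex is $u$. Note that $v\in\Reach_q(v)$.

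\begin{theorem}[Sparsity]\label{thm:wcol}
There are constants $d=d(t)$ and $c=c(t,q)$ such that every $K_{t,t}$-free string graph $G$ has at most $d|V(G)|$ edges, and has a linear order, computable in polynomial time, with $|\Reach_q(v)|\le c$ for all $v$.
\end{theorem}

Indeed, these graphs have linearly many edges and strongly sublinear separators~\cite{FP10}. Hence they have bounded expansion~\cite{DN16}, which gives the order~\cite{Zhu09,Dvorak13}.

\section{A skeleton for string graphs}\label{sec:strips}

The construction in this section follows~\cite{Klein06} and the skeleton lemma of~\cite{KM26}. We give a full proof, since we need it for arbitrary objects. The following definition records what we use about a face.

\begin{definition}[Strip]
A \emph{strip} of $G$ consists of the following.
\begin{itemize}
\item A walk $S=(s_1,\dots,s_{|S|})$ in $G$.
\item A graph $L$, and a map $\pi:V(L)\to V(G)$ sending adjacent vertices to equal or adjacent vertices.
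\item A possibly empty shortest path $N=(\nu_1,\dots,\nu_{|N|})$ of $L$, such that $S\cup\pi(N)$ is connected in $G$.
\item A relation ``$x\in V(L)$ is \emph{attached} to position $i$'', which implies that $\pi(x)$ is equal or adjacent to $s_i$. If $x$ is attached to $i$ and $y$ is attached to $j$, we require
\begin{equation}\label{eq:south}
|i-j|\le(1+\eps)\dist_L(x,y)+5.
\end{equation}
\end{itemize}
The \emph{size} of the strip is $|S|+|N|$. A vertex of $L$ is a \emph{rim vertex} if it is attached to some position or is within distance $1$ of $N$.
\end{definition}

\begin{lemma}[Skeleton]\label{lem:skeleton}
Given a string graph $G$ and a connected set $K$ with $|K|\ge2$, we can compute in polynomial time strips of total size $O(|K|/\eps)$ and a set $\Sigma\supseteq K$ such that:
\begin{enumerate}
\item[(i)] Every vertex of $\Sigma$ is within distance $1$ of the walk $S$ of some strip.
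\item[(ii)] Let $C\subseteq V(G)\setminus\Sigma$ be connected, and let $A\subseteq\Sigma$ consist of vertices with a neighbor in $C$. Then for some strip, $L$ has a connected subgraph whose vertices $\pi$ maps bijectively onto $C\cup A$, and in which the preimages of $A$ are rim vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
We first modify $H$ without changing $G$. For each $v\in K$, attach to $R_v$ a new node $p_v$ of degree $1$ that belongs only to $R_v$. Replace each node of degree above $3$ by a path of nodes of degree at most $3$, preserving planarity and membership in objects. Finally, subdivide every edge, and put the new node into exactly those objects that contain both ends of the edge.

We grow a connected subgraph $\Gamma$ of $H$. Each edge of $\Gamma$ is \emph{labeled} by an object containing both its ends. For a walk $W$ in $\Gamma$, let $\|W\|$ be the number of maximal runs of equal labels, counted cyclically if $W$ is closed. The labels of the runs form a walk in $G$.

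\emph{The initial tree.}
Order $K$ so that every vertex $v$ but the first has an earlier neighbor $u$. Start with the node $p_u$ of the first vertex. For each later $v$, take a path from $p_v$ to $p_u$ that runs first in $R_v$ and then in $R_u$. Label it accordingly, and add it to $\Gamma$ up to its first node in $\Gamma$. The result is a tree. Its only face, which we declare \emph{active}, has a boundary walk $W_0$ with $\|W_0\|=O(|K|)$.

Throughout, every node of $\Gamma$ has degree $1$ in $H$ or degree at least $2$ in $\Gamma$. Call a node $a$ of $\Gamma$ a \emph{port} if it is incident to an edge outside $\Gamma$. This edge is unique, and it leads to a subdivision node $a^\circ\notin\Gamma$. Thus a port determines one face, and one occurrence of $a$ on the boundary walk of that face. Every object containing $a^\circ$ contains $a$.

\emph{Adding shortcuts.}
Let $\varphi$ be the active face, as an open set, and let $W$ be its oriented boundary walk. A \emph{piece} is a component of $H[R_v\cap\varphi]$ for some $v$. Let $L$ be the intersection graph of the pieces, and let $\pi$ map each piece to its object. For distinct ports $a,b$ of $\varphi$, let $W[a,b]$ be the part of $W$ from $a$ forward to $b$. Let $m(a,b)$ be the fewest vertices on a path of $L$ from a piece containing $a^\circ$ to a piece containing $b^\circ$. Call $(a,b)$ a \emph{shortcut} if
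\[\|W[a,b]\|>(1+\eps)\,m(a,b)+3.\]

Choose a shortcut for which $W[a,b]$ has the fewest edges. Let $N$ be a path of $L$ attaining $m=m(a,b)$. Walk from $a$ through the pieces of $N$ in order to $b$, labeling each edge by the current object, and erase loops. This gives a path $P$ with at most $m$ runs, whose inner nodes lie in $\varphi$ and in pieces of $N$. Add $P$ to $\Gamma$. The face bounded by $W[b,a]$ and $P$ becomes active, and the face bounded by $W[a,b]$ and $P$ is \emph{finished}. The nodes $a$ and $b$ are no longer ports.

The finished face yields a strip with the above $L$, $\pi$, and $N$. Its walk $S$ is the sequence of labels of the runs of $W[a,b]$. The objects $s_1$ and $\pi(\nu_1)$ both contain $a$, so $S\cup\pi(N)$ is connected. Let $z$ be a port of $\varphi$ that occurs strictly inside $W[a,b]$, and let $i$ be the index of the run containing the edge before $z$. We attach every piece containing $z^\circ$ to position $i$. The object of such a piece meets $s_i$ in $z$.

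To check \eqref{eq:south}, let $x$ and $y$ be attached to $i$ and $j$ through ports $z$ and $z'$, with $z$ before $z'$. By the choice of $(a,b)$, the pair $(z,z')$ is not a shortcut. Hence
\[|i-j|\le\|W[z,z']\|\le(1+\eps)(\dist_L(x,y)+1)+3.\]

When no shortcut remains, the active face gives a last strip in the same way. Here $N$ is empty, and $S$ comes from the whole walk $W$, opened at a subdivision node. Every step adds an edge to $\Gamma$, so the procedure takes polynomial time.

\emph{Total size.}
Let $\sigma=\|W[a,b]\|$ in some step. Since $\|W[b,a]\|\le\|W\|+2-\sigma$, the step decreases $\|W\|$ by at least
\[\sigma-m-2>\frac{\eps\sigma+3}{1+\eps}-2\ge\frac{\eps\sigma}{2}.\]
The strip of this step has size $\sigma+m\le2\sigma$, and the last strip has size at most $\|W_0\|+1$. So the total is $O(|K|/\eps)$.

\emph{Properties (i) and (ii).}
Let $\Sigma$ be the set of objects containing a node of the final $\Gamma$. It contains $K$ because of the nodes $p_v$. The label of every edge of $\Gamma$ appears in some walk $S$, which gives (i).

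For (ii), the union of the objects of $C$ is connected and avoids $\Gamma$, so it lies in one face $\psi$ of $\Gamma$. Take the strip of $\psi$. Each object of $C$ is a single piece of this strip. For $v\in A$, choose a node that $R_v$ shares with an object of $C$, and let $x$ be the piece of $v$ containing it. Walk from this node inside $R_v$ to the first node $z$ of $\Gamma$. Then $z$ is a port of $\psi$ and $z^\circ\in x$. If $z$ is an inner node of $P$, then $z\in x$, so $x$ meets a piece of $N$. Otherwise $z$ occurs strictly inside the walk that defines $S$, so $x$ is attached. In both cases $x$ is a rim vertex.
\end{proof}

\section{The structure theorem for string graphs}\label{sec:structure}

\subsection{Simplifying a tree in a strip}

\begin{lemma}\label{lem:strip}
Given a strip of size $z$ and a fixed integer $k\ge2$, we can compute in polynomial time a set $M\supseteq S\cup\pi(N)$ of $O_{\eps,k}(z)$ vertices of $G$ with the following property. Let $F$ be a connected subgraph of $L$ with $w$ vertices, and let $A$ be a set of $j$ rim vertices of $F$, where $1\le j\le k$. Then $\pi(A)$ is contained in a connected set of at most $(1+5\eps)w+17j$ vertices, all within distance $1$ of $M$.
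\end{lemma}

\begin{proof}
Let the \emph{width} $h(q)$ be the distance in $L$ from $\nu_q$ to the nearest attached vertex, or $\infty$ if there is none. We have $h(q)\le h(q')+|q-q'|$.

\emph{Construction.}
Put $S\cup\pi(N)$ into $M$. For each power of two $D\le2z$, do the following. Let $g=\max\{1,\lfloor\eps D/(4k)\rfloor\}$, so that $D/g\le 8k/\eps$. Cut the indices of $N$ into blocks of $g$ consecutive indices, the last block being possibly shorter. Call an index $q$ \emph{critical} if $\eps D/(2k)\le h(q)\le D$.

In each block that has a critical index, fix one such index $q_0$. Fix also a vertex $x_0$ at distance $h(q_0)$ from $\nu_{q_0}$ that is attached to a position $i_0$. The \emph{portals} of the block are the vertices $\pi(\nu_q)$ with $|q-q_0|\le11D$ and $s_i$ with $|i-i_0|\le11D$, where $q\equiv i\equiv1\pmod g$. There are $O(k/\eps)$ portals. For every set of portals, compute a smallest connected set of $G$ containing it~\cite{DW71}. Add that set to $M$ if it has at most $3D$ vertices.

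\emph{Size.}
A block with a critical index contributes $O_{\eps,k}(D)$ vertices. Summed over all $D$, the last blocks contribute $O_{\eps,k}(z)$. For any other such block, charge $O_{\eps,k}(D/g)=O_{\eps,k}(1)$ to each of its indices $q$. These satisfy $|q-q_0|\le\eps D/(4k)$, and hence $\eps D/(4k)\le h(q)\le2D$. So an index is charged for only $O(\log(k/\eps))$ values of $D$, and $|M|=O_{\eps,k}(z)$.

\emph{Replacing $F$.}
If $w\ge z$, use $S\cup\pi(N)\cup\pi(A)$. Assume that $w<z$. Call a vertex of $A$ \emph{southern} if it is attached, and fix a position for it. Call the others \emph{northern}, and fix for each an index $q$ such that it is within distance $1$ of $\nu_q$. Since $N$ is a shortest path, these indices differ by at most $w+1$.

\textbf{Case 1.} \emph{There is no southern vertex.} Use $\pi(A)$ and the image of the subpath of $N$ between the extreme indices. This is at most $w+2+j$ vertices.

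\textbf{Case 2.} \emph{There is a southern vertex, and some northern index $q$ has $h(q)\ge\eps w/k$.} Take $D$ with $w\le D<2w$. The southern vertex shows that $h(q)\le w$, so $q$ is critical. Let $q_0,x_0,i_0$ belong to its block. Every northern index is within $3D$ of $q_0$. Every southern vertex is within distance $3D$ of $x_0$, so by \eqref{eq:south} its position is within $10D$ of $i_0$. Thus each vertex of $\pi(A)$ can be joined to a portal of the block along $S$ or $\pi(N)$, using at most $g$ further vertices.

The chosen portals lie in a connected set of at most $w+jg\le3D$ vertices, built from $\pi(F)$. So $M$ contains a connected set of at most $w+jg$ vertices through them. Adding the joining walks and $\pi(A)$ gives at most $w+2jg+j\le(1+\eps)w+3j$ vertices.

\textbf{Case 3.} \emph{There is a southern vertex, and every northern index $q$ has $h(q)<\eps w/k$.} For each northern index $q$, take a shortest path in $L$ from $\nu_q$ to an attached vertex $x_q$. If $h(q)\ge1$, this path with its two ends falls under Case~2. So in any case $\pi(\nu_q)$ and $\pi(x_q)$ lie in a connected set of at most $2h(q)+8$ vertices within distance $1$ of $M$.

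The southern vertices and the vertices $x_q$ have pairwise distance at most $(1+\eps)w+1$ in $L$. By \eqref{eq:south}, their positions lie in an interval of at most $(1+3\eps)w+8$ positions. This part of $S$, the sets above, and $\pi(A)$ form a connected set of size at most
\[(1+3\eps)w+8+j(2\eps w/k+8)+j\le(1+5\eps)w+17j.\qedhere\]
\end{proof}

\subsection{Stating and proving the structure theorem}

\begin{theorem}[Structure theorem]\label{thm:structure}
Let $\lambda=\lceil e^{1/\eps}\rceil+1$. Given a string graph $G$ and a connected set $K$ with $|K|\ge 2$, we can compute in polynomial time a set $M\supseteq K$ of size $O_\eps(|K|)$ with the following property. For every connected set $F$ that meets $K$, there is a connected set $F'\supseteq F\cap K$ with $|F'|\le(1+O(\eps))|F|$ whose vertices are all within distance $\lambda$ of $M$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:skeleton}, and apply Lemma~\ref{lem:strip} to every strip with $k=2^{\lceil1/\eps\rceil}$. Let $M$ be the union of $K$ and the resulting sets. Then $|M|=O_\eps(|K|)$, and $\Sigma$ is within distance $1$ of $M$.

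Let the \emph{level} of a vertex be its distance from $\Sigma$, and let $n_r$ be the number of vertices of $F$ at level $r$. Some $r$ with $1\le r\le\lambda-1$ satisfies
\begin{equation}\label{eq:level}
r\,n_r\le\eps|F|,
\end{equation}
since otherwise $|F|\ge\eps|F|\sum_{r=1}^{\lambda-1}1/r>|F|$. We keep the vertices of $F$ of level below $r$ and replace the rest.

Let $C_0$ be a component of the part of $F$ at level at least $r$. Let $X$ be its set of vertices at level exactly $r$, which is nonempty because $F$ meets $\Sigma$. Join each vertex of $X$ to $\Sigma$ by a shortest path, called a \emph{connector}. Let $A\subseteq\Sigma$ be the set of ends of the connectors, and let $C$ consist of $C_0$ and their inner vertices. By Lemma~\ref{lem:skeleton}(ii), $C\cup A$ lifts to a connected subgraph of one strip, with $w\le|C_0|+r|X|$ vertices, in which $A$ lifts to rim vertices.

If $|A|\ge2$, apply Theorem~\ref{thm:bd} to this subgraph and the lift of $A$, with exponent $\lceil 1/\eps\rceil$. We get at most $|A|$ trees with at most $(1+\eps)w+|A|$ vertices in total, and $\sum_i|A_i|\le2|A|$. Replace each tree using Lemma~\ref{lem:strip}. The union is a connected set that contains $A$, lies within distance $1$ of $M$, and has $(1+O(\eps))w+O(|A|)$ vertices. If $|A|=1$, then $A$ itself is such a set. Adding the connectors gives a connected set that contains $X$ and has at most $(1+O(\eps))|C_0|+O(r|X|)$ vertices. We substitute it for $C_0$.

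Let $F'$ be the result of all substitutions. Every edge of $G[F]$ that leaves $C_0$ does so from $X$, so $F'$ is connected. It contains $F\cap K$, which has level $0$, and it lies within distance $r+1\le\lambda$ of $M$. Its size is at most $(1+O(\eps))|F|+O(rn_r)$, and \eqref{eq:level} completes the proof.
\end{proof}

\section{A Steiner forest spanner for sparse string graphs}\label{sec:spanner}

In this section the instance is as in Theorem~\ref{thm:sparse}. We first show that small connected sets can be moved into a set of linear size. This is a weighted form of the tree closure lemma of Eiben et al.~\cite{Eiben19}.

\begin{lemma}\label{lem:closure}
For fixed $q$, given $M\subseteq V(G)$, we can compute in polynomial time a set $Y\supseteq M$ of size $O_{q,t}(|M|)$ with the following property. For every connected set $P$ that meets $M$ and has at most $q$ vertices, $Y$ contains a connected set $P'\supseteq P\cap M$ with $\omega(P')\le\omega(P)$.
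\end{lemma}

\begin{proof}
Take the order from Theorem~\ref{thm:wcol}. Let $M_0=M$ and $M_{i+1}=\bigcup_{v\in M_i}\Reach_q(v)$. Put $M_q$ into $Y$. For each $v\in M_q$ and each nonempty $A'\subseteq\Reach_q(v)$, add a lightest connected set of at most $q$ vertices containing $A'$, if there is one. Then $|Y|\le(1+q2^c)c^q|M|$.

Given $P$, there is an $i<q$ with $P\cap M_i=P\cap M_{i+1}$. Call this set $A$. Cut a spanning tree of $P$ at the vertices of $A$, obtaining edge-disjoint subtrees in which vertices of $A$ occur only as leaves. Consider one subtree. Let $A'$ be its set of vertices in $A$, and let $v$ be the largest of them. For $u\in A'\setminus\{v\}$, the smallest vertex on the $v$--$u$ path of the subtree is in $\Reach_q(v)\subseteq M_{i+1}$, and hence in $A$. So it is an end of the path, and it must be $u$.

Therefore $A'\subseteq\Reach_q(v)$, and $Y$ contains a connected set through $A'$ that is no heavier than the subtree. Let $P'$ be the union of $A$ and these sets. It is connected. Since $A$ is counted only once and the subtrees are disjoint outside $A$, we have $\omega(P')\le\omega(P)$.
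\end{proof}

\begin{theorem}[Steiner forest spanner]\label{thm:spanner}
We can compute in polynomial time a set $Y$ of size $O_\eps(\opt)$ that contains a feasible solution $F$ with $\omega(F)\le(1+O(\eps))\opt$ and $|F|=O(\opt)$.
\end{theorem}

\begin{proof}
\emph{Removing the free vertices.}
Let $G^\circ$ be the graph on the vertices of weight $1$ in which two vertices are adjacent if, in $G$, they are adjacent or have a common neighbor of weight $0$. The vertices of weight $0$ are independent. So $G^\circ$ is a string graph, represented by adding to each object its neighbors of weight $0$. For the same reason, $\opt$ is the fewest vertices in a solution in $G^\circ$. A connected set of $w$ vertices in $G^\circ$ extends to a connected set of $G$ with weight $w$ and at most $2w$ vertices.

\emph{Clustering.}
Run the $2$-approximation for the edge objective~\cite{AKR95} in $G^\circ$. It gives disjoint trees $K_1,K_2,\dots$ with at most $4\opt$ vertices in total, such that each demand lies in one of them. Contract each $K_i$ to a vertex of potential $|K_i|/\eps$, give all other vertices potential $0$, and apply Theorem~\ref{thm:pc} with unit edge lengths. After uncontracting, call the components of $Z\cup\bigcup_iK_i$ that contain some $K_i$ \emph{clusters}. Their total size is $O(\opt/\eps)$. Apply Theorem~\ref{thm:structure} in $G^\circ$ to each cluster, and let $M$ be the union of the outputs. Then $|M|=O_\eps(\opt)$, and $M$ contains all terminals.

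Take a spanning forest of an optimal solution in $G^\circ$, and let $Q$ be the set given for it by Theorem~\ref{thm:pc}. The trees $K_i$ in $Q$ have at most $\eps\opt$ vertices in total, and we use them to serve their own demands. In each tree of the optimal forest, the terminals of the remaining demands lie in a single cluster. If there are such terminals, replace the tree using Theorem~\ref{thm:structure} for that cluster. Otherwise discard the tree.

Back in $G$, we obtain connected sets such that each demand lies in one of them. They have total weight $(1+O(\eps))\opt$ and total size $O(\opt)$. They lie within distance $\lambda'=2\lambda+1$ of $M$.

\emph{Cutting into small sets.}
Let $s=\lceil\lambda'/\eps\rceil$ and $q=(3s+1)(\lambda'+1)$. Split a spanning tree of each of these sets by Observation~\ref{obs:chop}, leaving it whole if it has fewer than $s$ edges. For each shared vertex, fix a shortest path to $M$ and add it to every subtree containing that vertex. The resulting sets have at most $q$ vertices each. Their total weight exceeds the previous total by $O(\lambda'\opt/s)=O(\eps\opt)$. Subtrees that shared a vertex now share a vertex of $M$.

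Let $Y$ be given by Lemma~\ref{lem:closure} for $M$ and $q$, and replace each small set as in that lemma. All vertices of $M$ in a set are retained, so the union is a feasible solution in $Y$ of weight $(1+O(\eps))\opt$.

Let $F$ be a minimal feasible subset of this union. Root a spanning tree of each component of $F$ at a terminal. By minimality, every vertex of weight $0$ has a child, and that child has weight $1$. Hence $|F|\le2\omega(F)$.
\end{proof}

\section{Contraction decomposition for sparse string graphs}\label{sec:contract}

As in~\cite{KM26}, we decompose a planar proxy and lift the result. The proxy is built in a bounded number of rounds, each treating pairwise disjoint objects, in the spirit of the Lipschitz embedding of~\cite{KM26}.

\begin{theorem}[Contraction decomposition]\label{thm:contract}
Fix $t$ and $0<\eta<1$. Given a $K_{t,t}$-free string graph $G$ with $n$ vertices, we can find in polynomial time a set $X$ of at most $\eta n$ vertices such that $\tw(G/X)=O_{t,\eta}(1)$.
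\end{theorem}

\begin{proof}
Let $\Delta=\lceil4d/\eta\rceil$, with $d$ from Theorem~\ref{thm:wcol}. Let $X_0$ be the set of vertices of degree above $\Delta$, so that $|X_0|\le\eta n/2$. Merge each component of $G[X_0]$ into one \emph{big} object. Big objects are pairwise disjoint. The other objects are \emph{small}, and each meets at most $\Delta$ other objects. Delete from $H$ every node and edge that is not contained in an object.

\emph{The planar proxy.}
We partition $V(H)$ into connected \emph{parts}. Color the small objects properly with colors $0,\dots,\Delta$, and process them in order of color. If no node of $R_v$ has been assigned, make $R_v$ a new part with \emph{root} $v$. Otherwise, as long as $R_v$ has an unassigned node adjacent to an assigned node of $R_v$, put the former into the part of the latter.

Suppose a node is assigned while an object $v$ of color $i$ is processed. Then the root of its part is joined to $v$ by a path of small objects of length at most $i$. This follows by induction: the node either starts a new part, or inherits its part from a node of $R_v$ that was assigned for an object of smaller color. So each part is covered by at most $(\Delta+1)^\Delta$ small objects, and it meets at most $p=(\Delta+1)^{\Delta+1}$ objects.

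Each component of the unassigned nodes lies in one big object. If it is adjacent to a part, add it to that part, which already meets this big object. Otherwise it is the whole big object, and it becomes a new part. There are at most $n$ parts, each meeting at most $p$ objects. Contract them to obtain a simple planar graph $Q$. Every edge of $H$ lies in an object, so the objects meeting a connected set of parts form a connected set of $G/X_0$.

\emph{Lifting.}
Apply Theorem~\ref{thm:planarcd} to $Q$ with $k=\lceil12p/\eta\rceil$. The smallest class $E'$ has at most $3n/k$ edges. Let $X$ consist of $X_0$ and all small objects that meet an endpoint of an edge of $E'$. Then $|X|\le\eta n/2+6pn/k\le\eta n$.

For each component of $E'$, all objects that meet it become one vertex of $G/X$. Thus each vertex of $G/X$ corresponds to a connected set of nodes of $Q/E'$, the sets of adjacent vertices intersect, and each node lies in at most $p$ sets. In a tree decomposition of $Q/E'$, replace each node by the vertices whose sets contain it. This gives a tree decomposition of $G/X$ of width $O(pk)$.
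\end{proof}

\section{Algorithm for Steiner Forest}\label{sec:algo}

\subsection{Graphs of bounded treewidth}

The known schemes for bounded treewidth are stated for edge lengths. We prove the version we need. Restricting the partitions of active terminals is the idea of Bateni, Hajiaghayi, and Marx~\cite{BHM11}. Using nets on a decomposition of logarithmic depth follows Feldmann and Lampis~\cite{FL24}.

\begin{lemma}\label{lem:dp}
For every fixed treewidth bound, we can find in polynomial time a solution of \textsc{Steiner Forest} whose weight is at most $\omega(F)+\eps|F|$ for every feasible $F$.
\end{lemma}

\begin{proof}
Let $n=|V(G)|$. Compute a rooted binary tree decomposition with bags $B_i$ of size at most $k=O(\tw(G)+1)$, with $h=O(\log n)$ levels, and with an empty root bag~\cite{BH98}. Let $V_i$ be the union of the bags in the subtree of $i$, and let $I_i=V_i\setminus B_i$. The sets $I_i$ on one level are disjoint. A terminal is \emph{active} at $i$ if it is in $I_i$ and has a demand partner outside $I_i$. In a feasible solution, the component of an active terminal meets $B_i$.

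\emph{A polynomial family of maps.}
For each integer $0\le\delta\le n$, fix a maximal set $Z_{i,\delta}$ of terminals active at $i$ with pairwise distance above $2\delta$. Assign every active terminal to a member of $Z_{i,\delta}$ within distance $2\delta$. Let $\mathcal A_i$ consist of the maps from the active terminals to $B_i$ that, for some $\delta$ with $|Z_{i,\delta}|\le k+2kh/\eps$, are constant on the classes of this assignment. Then $|\mathcal A_i|\le(n+1)k^{k+2kh/\eps}$, which is polynomial. Call a solution \emph{conforming} if, for every $i$, some $\beta\in\mathcal A_i$ maps each active terminal to a vertex of its own component.

Given a feasible $F$, put $c_i=|F\cap I_i|$ and $\delta_i=\lfloor\eps c_i/(2kh)\rfloor$. The balls of radius $\delta_i$ around the members of $Z_{i,\delta_i}$ are disjoint. Each contains a vertex of $B_i$, or else contains $\delta_i+1$ vertices of $F\cap I_i$ on a path towards $B_i$. Hence $|Z_{i,\delta_i}|\le k+2kh/\eps$.

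For each $i$, while an active terminal and the member of $Z_{i,\delta_i}$ assigned to it lie in different components of the current solution, add a shortest path between them. This happens at most $k$ times for $i$, since the active terminals lie in at most $k$ components of $F$. In total we add at most $\sum_i2k\delta_i\le\eps|F|$ vertices. The result is conforming. It remains to find a lightest conforming solution.

\emph{The dynamic program.}
A state at $i$ is a tuple $(U,\sigma,\tau,\beta)$. The set $U\subseteq B_i$ contains all terminals of $B_i$ and describes the solution in the bag. The partitions $\sigma$ and $\tau$ of $U$ describe the components of the solution within $V_i$ and within $G$, respectively. The map $\beta\in\mathcal A_i$ takes values in $U$. States at $i$ and its children are \emph{compatible} if the following hold, where $U^*$ is the union of their sets $U$.
\begin{enumerate}
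\item The sets $U$ agree on common bag vertices.
\item Let $\sigma^*$ be the partition of $U^*$ generated by the children's partitions $\sigma$ and the edges of $G[U]$. Its restriction to $U$ is $\sigma$.
\item Let $\tau^*$ be the partition of $U^*$ generated by $\sigma^*$ and $\tau$. Its restrictions to the children's sets are their partitions $\tau$.
\item Say that a demand \emph{closes} at $i$ if it is contained in $I_i$, but in $I_{i'}$ for no child $i'$. Let $x$ be active at $i$ or belong to such a demand, and let $i'$ be the child with $x\in V_{i'}$. If $x\in B_{i'}$, put $\hat x=x$. Otherwise $x$ is active at $i'$, and we let $\hat x$ be its image under the map of $i'$. We require that $\tau^*$ joins $\hat x$ to $\beta(x)$ for every active $x$, and joins $\hat x$ to $\hat y$ for every demand $\{x,y\}$ that closes at $i$.
\end{enumerate}

Consider a compatible choice of states at all bags, and let $F^*$ be the union of the sets $U$. By induction from the leaves, each $\sigma$ has its intended meaning for $F^*$. By induction from the root, so does each $\tau$, and $\tau^*$ is the partition of $U^*$ by the components of $F^*$. Condition~4 then shows, from the leaves upwards, that $x$ and $\beta(x)$ are connected in $F^*$. Every demand closes somewhere, so $F^*$ is feasible. Conversely, a conforming solution gives a compatible choice of states. There are polynomially many states, so a choice minimizing $\omega(F^*)$ can be found bottom-up.
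\end{proof}

\subsection{The approximation scheme}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Compute $Y$ by Theorem~\ref{thm:spanner}, and let $f=O_\eps(1)$ be such that $|Y|\le f\cdot\opt$. Apply Theorem~\ref{thm:contract} to $G[Y]$ with $\eta=\eps/f$, obtaining a set $X$ with $|X|\le\eps\opt$. In $G[Y]/X$, give weight $0$ to the vertices that come from $X$, and drop the demands whose ends have been identified.

The solution $F$ of Theorem~\ref{thm:spanner} maps to a solution of this instance of no larger weight or size. So Lemma~\ref{lem:dp} finds a solution of weight $(1+O(\eps))\opt$. Undoing the contractions and adding $X$ gives a solution in $G$, at an extra cost of at most $\eps\opt$.
\end{proof}

\section{Sparsifying cliques and placing relays}\label{sec:sparsify}

\subsection{Similarly sized fat objects}

We adapt the hub sparsification of~\cite{KM26} to forests and free vertices.

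\begin{proof}[Proof of Theorem~\ref{thm:fat}]
Every solution contains all terminals, so we may change their weights to $0$. Call the objects of weight $1$ \emph{paid}. Contract each component of the objects of weight $0$ into a \emph{blob}, and drop the demands inside a blob. Distinct blobs are disjoint. Each object contains a disk of radius $1$ and has diameter at most $\alpha$, so a disk of radius $R\ge\alpha$ meets $O(R^2)$ blobs.

Assign each paid object to an integer point that it contains. The objects assigned to one point form a \emph{cell}, which is a clique. Choose one \emph{hub} in each cell. Let $s=\lceil1/\eps\rceil$ and $q=3s+1$. A connected set $P$ of at most $q$ paid objects \emph{serves} a set $A$ of blobs and hubs if each member of $A$ is in $P$ or adjacent to $P$. For each nonempty $A$ that can be served, \emph{keep} one smallest set serving it. This takes polynomial time, because a given $P$ serves only $O_\eps(1)$ sets. Let $G'$ be the graph induced by the blobs, the hubs, and the kept sets.

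\emph{The graph $G'$ is sparse.}
Suppose the set kept for $A$ meets a given cell. Then all members of $A$ meet a fixed disk of radius $O(q\alpha)$ around that cell, so there are $O_\eps(1)$ possible sets $A$. Hence $G'$ has $O_\eps(1)$ objects in each cell, and its paid objects have degree less than some $t=O_\eps(1)$. The blobs are independent, so $G'$ is $K_{t,t}$-free.

\emph{The graph $G'$ contains a good solution.}
Take an optimal solution that contains all blobs, and let $P$ be a component of its paid objects. Split a spanning tree of $P$ by Observation~\ref{obs:chop}, leaving it whole if it has fewer than $s$ edges. For each shared vertex, add the hub of its cell to the solution. Each subtree serves the set consisting of its adjacent blobs and the hubs of its shared vertices. Replace it by the set kept for these.

The replacements are linked through the hubs, so all blobs adjacent to $P$ remain connected. We use at most $(1+2/s)|P|$ paid objects. Thus the optimum $\opt'$ of $G'$ is at most $(1+2\eps)\opt$.

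\emph{Applying Theorem~\ref{thm:sparse}.}
Let $b$ be the number of blobs that belong to a demand. Each of them is adjacent to a paid object of an optimal solution, so $b=O(\alpha^2)\opt$. Give these blobs weight $1$. This adds exactly $b$ to the weight of every solution, and $G'$ now satisfies the assumptions of Theorem~\ref{thm:sparse}. Run it with accuracy $\eps/\alpha^2$. The solution has original weight at most
\[(1+\eps/\alpha^2)(\opt'+b)-b=(1+O(\eps))\opt.\qedhere\]
\end{proof}

\subsection{Relays in the plane}

\begin{proof}[Proof of Theorem~\ref{thm:relay}]
Suppose first that we know a number $U\ge\opt$. Every relay of an optimal solution is within distance $U$ of $P$. Let $Z$ be the set of the $O(|P|U^2)$ integer points within distance $U+1$ of $P$. Let $s=\lceil1/\eps\rceil$ and $q=3s+1$.

Say that a set of points \emph{serves} $A\subseteq P\cup Z$ if its communication graph is connected and every point of $A$ is within distance $1$ of it. For every $A$ with $|A|\le6q$, find a smallest set of at most $q$ points serving $A$, if there is one. This is a semialgebraic problem with a bounded number of variables and constraints. It can be solved in polynomial time, and the coordinates returned are algebraic numbers of bounded degree~\cite{BPR06}. Let $C$ consist of $Z$ and all points found.

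We claim that $C$ contains a solution of size at most $(1+2\eps)\opt$. Split a spanning tree of each component of the relays of an optimal solution by Observation~\ref{obs:chop}, leaving small trees whole. For each shared relay, add a nearest integer point, which is in $Z$ and within distance $1$. A relay is adjacent to at most five components of the communication graph of $P$, since among any six points in a disk of radius $1$, two are within distance $1$.

For a subtree, let $A$ contain the integer points of its shared relays, and one adjacent point from each component of $P$ adjacent to it. Then $|A|\le6q$ and the subtree serves $A$, so we can replace it by the set found for $A$. As in the previous proof, all connections are preserved, and the number of relays grows by a factor of at most $1+2/s$. This proves the claim.

Now apply Theorem~\ref{thm:fat} to the disks of diameter $1$ centered at $P\cup C$, suitably scaled, where exactly the disks of $P$ are free. Their arrangement can be computed in polynomial time, as each predicate involves a bounded number of centers.

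Finally, try $U=1,2,4,\dots$, and stop when a solution with at most $U$ relays is returned. At that point $U\ge\opt$, so the solution is near-optimal. This happens for some $U=O(\opt+1)$.
\end{proof}

\section{Lower bound for the edge objective}\label{sec:lower}

The number of edges of a forest is its number of vertices minus its number of components. We show that it is hard to maximize the number of components.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Consider a family of triples on $n$ elements in which every element is in at most $B$ triples. By Petrank~\cite{Petrank94}, there are constants $B$ and $\gamma>0$ for which it is NP-hard to distinguish the following cases: the elements can be partitioned into triples of the family, or at most $(1-\gamma)n/3$ of its triples are pairwise disjoint.

Color the triples with $3B$ colors so that intersecting triples get different colors. Number the three pairs in each triple by $1,2,3$. Let $f_1,\dots,f_J$ be all functions from the colors to $\{1,2,3\}$, so $J$ is a constant. Let $E_j$ contain, for each triple, the pair whose number is the value of $f_j$ on the color of the triple. Call a set of elements \emph{good} if it contains a pair from every $E_j$.

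Every triple of the family is good. No other set $A$ of at most three elements is good. Indeed, the triples that meet $A$ in two elements intersect each other, so they have different colors. Each has only one pair inside $A$, and some $f_j$ avoids all these pairs.

We place points on the vertical lines $x=0,1,\dots,J$, at heights in $[0,1]$. Each point is owned by an element. Every element owns one point on each line. In addition, for each pair $\{u,v\}\in E_j$ we place a point owned by $u$ on line $j-1$ and a point owned by $v$ on line $j$, at the same height. Apart from these pairs, all heights are distinct. Join points at distance at most $1$. Each line is a clique, and the only other edges are those created for the pairs in the sets $E_j$. Any two points with the same owner form a demand. The number of points is $n'=O(n)$, and all are terminals.

The points owned by a nonempty set of elements induce a connected graph exactly if the set is good. So the fewest edges in a Steiner forest is $n'$ minus the largest number of classes in a partition of the elements into good sets. In the first case this number is $n/3$. In the second case, let $a\le(1-\gamma)n/3$ be the number of classes of size three. The number of classes is then at most
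\[a+\frac{n-3a}{4}\le\frac n3-\frac{\gamma n}{12}.\]
The two optima differ by $\Omega(n)$ and are both $O(n)$, which proves the theorem.
\end{proof}

\end{document}
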